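\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand \RR {{\mathbb R}}
\newcommand \TT {{\mathbb T}}
\newcommand \Prob {{\mathbb P}}
\newcommand \MM {{\mathcal M}}
\newcommand \hM {{\widehat{\mathcal M}}}
\newcommand \LL {{\mathcal L}}
\newcommand \WW {{\mathcal W}}
\newcommand \OO {{\mathcal O}}
\newcommand \PP {{\mathcal P}}
\newcommand \mm {{\mathfrak m}}
\newcommand \g {{\bf g}}
\newcommand \hol {{\mathrm{hol}}}
\newcommand \tr {{\mathrm{tr}}}
\newcommand \eps {\varepsilon}
\newcommand \la {\lambda}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{The Dimension of the Spectrum of Translation Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
On an arbitrary translation surface, in almost every direction, the spectral measures of the translation flow are shown to have a local dimension almost everywhere. Away from the obvious eigenvalues this dimension takes finitely many values, all strictly between $0$ and $1$, and only one value if the surface is primitive (Theorem \ref{dimthm}). The proof rests on a limit theorem for the renormalization of spectrally typical frequencies (Theorem \ref{limthm}).
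\end{abstract}

\tableofcontents

\section{Introduction.}

\subsection{Outline of the main results.}

The limit theorems of A.~Bufetov \cite{B} give the growth of the variance of ergodic integrals of a translation flow. In spectral terms, they concern the frequency zero. Ya.~Sinai asked for the local asymptotics of the spectral measures in general (see \cite{BS1}). Theorem \ref{dimthm} gives the logarithmic asymptotics at almost every frequency with respect to the spectral measure itself. It holds for {\it every} translation surface in almost every direction, and so for the billiard in every rational polygon.

Renormalization acts on frequencies through a flow on a bundle of cohomology tori. Since spectral measures are singular, the frequencies they charge need not be typical for the Haar measure on these tori. The main object of this paper is another invariant measure $\mm$, built from the spectral resolutions of the vertical and the horizontal flow taken together. Theorem \ref{limthm} states that the orbit of a spectrally typical frequency is distributed according to $\mm$. The dimension of the spectrum is the dimension of $\mm$ in the direction of frequency.

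\subsection{The dimension of spectral measures.}

Let $X=(M,\omega)$, $\omega=dx+i\,dy$, be a translation surface of area one, and let $h_t^\theta$ be the flow in the direction $\theta$. Write $e(t)=\exp(2\pi it)$, $B(\la,r)=[\la-r,\la+r]$ and $B_r=B(0,r)$. The spectral measure of $f\in L^2(X)$ is defined by
$$
\langle f\circ h_t^\theta,f\rangle=\int e(-\la t)\,d\sigma_f^\theta(\la).
$$
A measure $\sigma$ on $\RR$ has {\it exact dimension} $\delta$ if
$$
\lim_{r\to0}\frac{\log\sigma(B(\la,r))}{\log r}=\delta\quad\text{for $\sigma$-almost every }\la .
$$

A {\it translation covering} is a holomorphic map $\pi:(M,\omega)\to(M',\omega')$ with $\pi^*\omega'=\omega$. Call $X$ {\it primitive} if it has genus at least two and every translation covering with domain $X$ has degree one.

If the form $\la\,dy+\mu\,dx$ has integer periods, then $e(\int\la\,dy+\mu\,dx)$ is an eigenfunction in all directions at once. Let ${\mathcal K}(X)$ be the closed span of these functions. Unless $X$ admits a nonconstant affine map to the circle, ${\mathcal K}(X)$ consists of the constants.

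\begin{theorem}\label{dimthm}
For any translation surface $X$ of genus at least two there exist an orthogonal decomposition
$$
L^2(X)={\mathcal K}(X)\oplus{\mathfrak H}_1\oplus\dots\oplus{\mathfrak H}_l,
$$
invariant under all the flows $h_t^\theta$, and numbers $\delta_1,\dots,\delta_l\in(0,1)$ with the following property. For almost every $\theta$ and every nonzero $f\in{\mathfrak H}_i$, the measure $\sigma_f^\theta$ has exact dimension $\delta_i$.

If $X$ is primitive, then $l=1$, and $\delta_1$ depends only on the closure of the $SL(2,\RR)$-orbit of $X$.
\end{theorem}

In particular, each connected component of a stratum has a single spectral dimension, shared by Masur--Veech almost all of its translation flows. No regularity of $f$ is required.

For typical surfaces, singularity of the spectrum goes back to W.~Veech \cite{V}. Weak mixing was proved by A.~Avila and G.~Forni \cite{AF} for typical surfaces, by Avila and V.~Delecroix \cite{AD} for non-arithmetic Veech surfaces, and by F.~Arana-Herrera, J.~Chaika and Forni \cite{ACF} for all surfaces without a circle factor. Theorem \ref{dimthm} recovers weak mixing in almost every direction in these cases, and does not use it.

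H\"older upper bounds for spectral measures of typical flows are due to Bufetov and B.~Solomyak \cite{BS1,BS3} and to Forni \cite{Fo}. In \cite{BS2} the lower local dimension at a given frequency is expressed through a pointwise upper Lyapunov exponent of a twisted cocycle. H.~Rajabzadeh and P.~Safaee \cite{RS} showed that the top exponent of this cocycle is positive for the Haar measure. To my knowledge, the existence of the dimension is new even for typical surfaces of genus two.

\begin{corollary}\label{rates}
For almost every $\theta$ and every nonzero $f\in{\mathfrak H}_i$ we have
$$
\Big\|\int_0^Te(\la t)\,f\circ h_t^\theta\,dt\Big\|_{L^2}=T^{1-\delta_i/2+o(1)}\quad\text{for $\sigma_f^\theta$-almost every }\la,
$$
$$
\frac1T\int_0^T|\langle f\circ h_t^\theta,f\rangle|^2dt\ \geq\ T^{-\delta_i+o(1)} .
$$
The last relation is an equality for a dense set of $f\in{\mathfrak H}_i$.
\end{corollary}

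Thus $\delta_i$ is the best possible exponent of weak mixing on ${\mathfrak H}_i$.

\begin{corollary}\label{iet}
For any interval exchange ${\bf T}$ of $\RR/{\mathbb Z}$ there is a finite subset of $(0,1)$ with the following property. For almost every $\alpha$, every continuous spectral measure of $x\mapsto{\bf T}(x+\alpha)$ has almost everywhere a local dimension belonging to that subset.
\end{corollary}

\subsection{The limit theorem for frequencies.}\label{introlim}

Let $X$ be primitive, let $\MM$ be its orbit closure, and let $\Prob$ be the affine probability measure on $\MM$. For $Y\in\MM$, let $\WW_Y\subset H^1(M,\RR)$ be the smallest rational subspace containing the projection of the tangent space of $\MM$ to absolute cohomology. Set
$$
\TT_Y=\WW_Y/(\WW_Y\cap H^1(M,{\mathbb Z})),\qquad \hM=\{(Y,\eta):Y\in\MM,\ \eta\in\TT_Y\}.
$$
The Teichm\"uller flow $\g_s$, which replaces $(dx,dy)$ by $(e^sdx,e^{-s}dy)$, acts on $\hM$ by $\g_s(Y,\eta)=(\g_sY,\eta)$.

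Let $h^+$ and $h^-$ be the vertical and the horizontal flow on $Y$. The {\it hook} with sides $(a,b)$ at $x$ is the path that follows $h^+$ for time $b$ and then $h^-$ for time $a$. For a cycle $\gamma$ write $\hol(\gamma)=(\int_\gamma dx,\int_\gamma dy)$. For $\gamma\in H_1(M,{\mathbb Z})$, let $A_\gamma$ be the set of points at which the hook with sides $\hol(\gamma)$ closes up and represents $\gamma$. We shall see that
\begin{equation}\label{series}
\sum_\gamma {\rm Area}(A_\gamma)\,e(\eta(\gamma))
\end{equation}
is the Fourier series of a probability measure $\mm_Y$ on $\TT_Y$. Set $\mm=\int\mm_Y\,d\Prob(Y)$.

\begin{theorem}\label{limthm}
Let $X$ be primitive, and let $X^\theta=(M,\omega^\theta)$ be $X$ rotated so that the direction $\theta$ becomes vertical. The measure $\mm$ is invariant and ergodic under $\g_s$. For almost every $\theta$, every $f\perp{\mathcal K}(X)$ and $\sigma_f^\theta$-almost every $\la$ we have
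$$
\lim_{S\to\infty}\frac1S\int_0^S\Phi\big(\g_s(X^\theta,\la\,\Im\omega^\theta)\big)\,ds=\int\Phi\,d\mm\quad\text{for all }\Phi\in C_c(\hM).
$$
\end{theorem}

{\bf Remark.} Closed hooks are the homoclinic configurations that produce atoms of limit distributions in \cite{B}. The bundle of tori is the setting of Veech's criterion for eigenvalues \cite{V} and of \cite{AF,BS2,Fo}.

{\bf Question.} The dimension is given by the integral (\ref{defdelta}) below. Can it be evaluated, for instance in genus two?

\section{Construction of the measure $\mm$.}

\subsection{Orbit closures.}

We use the following results. As is customary, they are applied to strata with marked points and to finite orbifold covers of strata.
\begin{enumerate}
\item[(A)] (Eskin--Mirzakhani \cite{EM}, Eskin--Mirzakhani--Mohammadi \cite{EMM}.) Every $SL(2,\RR)$-orbit closure is a properly immersed connected orbifold, given in period coordinates by real linear equations. It carries an ergodic invariant probability measure of Lebesgue class. There are countably many orbit closures.
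\item[(B)] (Chaika--Eskin \cite{CE}.) For every surface and almost every direction, the Teichm\"uller orbit equidistributes with respect to this measure.
\item[(C)] (Wright \cite{W}; Filip \cite[Corollary 1.3]{Fi}.) The spaces $\WW_Y$ form a flat bundle, the sum of the Galois conjugates of the projected tangent bundle. The Kontsevich--Zorich cocycle has no zero exponents on it.
\item[(D)] (M\"oller \cite{Mo}; see also \cite{AW}.) A surface $C$ that does not cover a torus has a translation covering $C\to C_{\min}$ which factors through every translation covering with domain $C$.
\item[(E)] (Kerckhoff--Masur--Smillie \cite{KMS}; Masur \cite{Mas}.) Every translation surface is ergodic in almost every direction and contains a cylinder.
\end{enumerate}
We delete from $\MM$ its locus of self-intersection, a closed invariant null set which the orbit of $X$ avoids.

Put $\g=\g_{\log2}$. A point is {\it generic} for a measure if its $\g$-orbit equidistributes. Affine measures are mixing, hence ergodic for $\g$. By extremality, equidistribution under the flow then implies genericity.

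\subsection{Reduction to primitive surfaces and tori.}

Choose a translation covering $X\to X'$ with $X'$ of least genus, so that $X'$ is primitive or a torus. Let $\Sigma\subset X'$ be a finite nonempty set containing the zeros and the branch points. Functions on $X$ are sections of a flat unitary bundle with finite monodromy over $X'\setminus\Sigma$. Splitting this bundle into irreducible ones gives a decomposition of $L^2(X)$ that is invariant in all directions. The spaces ${\mathfrak H}_i$ are its summands with the common eigenfunctions removed.

From now on $X$ denotes $X'$, rescaled to area one and endowed with $\Sigma$ and with one irreducible bundle $\LL$ of rank $d$. Isomorphism classes of such data form a finite cover of a stratum, and $\MM$ is the orbit closure in that cover.

For a closed real form $\eta$, let $L_\eta$ be the trivial line bundle with connection ${\rm d}+2\pi i\eta$. Up to isomorphism, it depends only on the class of $\eta$ modulo integer classes. Suppose that $\LL=L_{\eta_0}$ with $\eta_0\in\TT_X$. If $X$ is a torus, then common eigenfunctions span the sections, and there is nothing to prove. Otherwise we replace $\LL$ by the trivial bundle and keep $\eta_0$ as a parameter. It remains to study the sections of $\LL\otimes L_{\eta_0}$ in two cases:
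\begin{enumerate}
\item[(I)] $X$ is primitive, $\LL$ is trivial, and $\eta_0\in\TT_X$;
\item[(II)] no bundle $\LL\otimes L_\eta$, $\eta\in\TT_X$, has a nonzero flat section, and $\eta_0=0$.
\end{enumerate}
Condition (II) is locally constant, so it then holds throughout $\MM$. Let $\OO\subset\hM$ be the zero section in case (I) and the empty set in case (II).

The following properties hold for $\Prob$-almost every $Y$.
\begin{enumerate}
\item[(G1)] If $X$ is primitive, then so is $Y$. Indeed, coverings of a given degree form a closed invariant set, which does not contain $X$.
\item[(G2)] The map $\hol$ is injective on the character group $\Gamma_Y$ of $\TT_Y$, which is a quotient of $H_1(M,{\mathbb Z})$. Indeed, an integer class whose holonomy vanishes on a set of positive measure annihilates the tangent space, hence $\WW_Y$.
\item[(G3)] The only measurable sections of ${\rm End}\,\LL$ invariant under the vertical flow are the scalar constants. This follows from (E), applied to the Galois cover trivializing $\LL$, and from Schur's lemma.
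\end{enumerate}

\subsection{The joint spectral measure of the two flows.}

For $Z=(Y,\eta)\in\hM$, let $L^2(Z)$ be the space of square-integrable sections of $\LL\otimes L_\eta$. Define unitary groups $U_t^\pm$ by letting $U_t^\pm u(x)$ be the value $u(h_t^\pm x)$ transported back to $x$ along the orbit. Write
$$
U_t^\pm=\int e(-\la t)\,dE^\pm(\la),\qquad \sigma_u^Z(I)=\|E^+(I)u\|^2 .
$$
For $\xi=(\la,\mu)$ put $Z+\xi=(Y,\eta+\la\,dy+\mu\,dx)$, where $dx,dy$ are the forms of $Y$. We abbreviate $Z+(\la,0)$ to $Z+\la$. Passing to $Z+\xi$ multiplies $U_t^+$ by $e(\la t)$ and $U_t^-$ by $e(\mu t)$.

For $x\in A_\gamma$, let $G_\gamma(x)$ be the transport in $\LL$ backwards along the closed hook. Set
$$
\kappa_\gamma(Y)=\frac1d\int_{A_\gamma}\tr\,G_\gamma .
$$
Then $\kappa_0=1$, and in case (I) we have $\kappa_\gamma={\rm Area}(A_\gamma)$. The function $\kappa_\gamma$ is continuous in $Y$: as long as the hook avoids $\Sigma$, both the condition $x\in A_\gamma$ and the trace are locally constant in $(Y,x)$.

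\begin{proposition}\label{joint}
There is a Radon measure $\rho_Z$ on $\RR^2$ such that
$$
\rho_Z(I\times J)=\frac1d\,\|E^+(I)E^-(J)\|_{HS}^2 ,
$$
where $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm. It depends continuously on $Z$ in the vague topology, and in the sense of distributions
\begin{equation}\label{trace}
\rho_Z=\sum_\gamma\kappa_\gamma(Y)\,e\big((\eta+\la\,dy+\mu\,dx)(\gamma)\big)\,d\la\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
For $p,q\in C_c^\infty(\RR)$ let $K_{p,q}=\iint p(b)q(a)U_b^+U_a^-\,db\,da$. The map $(a,b)\mapsto h_a^-h_b^+x$ is a piecewise translation. So $K_{p,q}$ is an integral operator, whose kernel at $(x,y)$ is a sum over the hooks from $x$ to $y$.

Two hooks at $x$, with sides $(a,b)$ and $(a',b')$, have the same endpoint exactly when $h_{b'}^+x\in A_\gamma$ for some $\gamma$ with $\hol(\gamma)=(a-a',b-b')$. Writing $\hol(\gamma)=(a_\gamma,b_\gamma)$, we obtain
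$$
\frac1d\langle K_{p,q},K_{p',q'}\rangle_{HS}=\sum_\gamma\kappa_\gamma\,e(\eta(\gamma))\iint p(b+b_\gamma)q(a+a_\gamma)\overline{p'(b)q'(a)}\,db\,da .
$$
Only classes of loops of bounded length contribute. The sum is therefore finite, locally uniformly in $Y$.

The operator $K_{p,q}$ is the product of $\int\hat p\,dE^+$ and $\int\hat q\,dE^-$. Hence $E^+(I)E^-(J)$ is Hilbert--Schmidt for bounded $I$ and $J$. Left multiplication by $E^+$ and right multiplication by $E^-$ are commuting spectral resolutions on the space of Hilbert--Schmidt operators. Their joint resolution, evaluated at $E^+(I)E^-(J)$, defines $\rho_Z$ on $I\times J$.

The last identity is now (\ref{trace}), tested against a family of functions with dense span in the Schwartz space. Multiplying $p$ and $q$ by characters shows that the masses of unit squares are bounded, locally uniformly in $Y$. Continuity of $\rho_Z$ then follows from that of the $\kappa_\gamma$.
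\end{proof}

Three properties are immediate from the definition:
\begin{enumerate}
\item $\rho_{Z+\xi}$ is the translate of $\rho_Z$ by $-\xi$;
\item $\rho_{\g_sZ}$ is the image of $\rho_Z$ under $(\la,\mu)\mapsto(e^s\la,e^{-s}\mu)$;
\item $\rho_Z(I\times\RR)=0$ if and only if $E^+(I)=0$.
\end{enumerate}

\subsection{The Palm measure.}

Consider the image of $d\eta\,\rho_{(Y,\eta)}(d\xi)$ under the map $(\eta,\xi)\mapsto(\eta+\xi,\xi)$ of $\TT_Y\times\RR^2$. By the first property it is invariant under translations of the second coordinate. It is thus the product of a measure $\mm_Y$ with Lebesgue measure; this is the usual construction of a Palm measure. By (\ref{trace}), for $\beta\in\Gamma_Y$ we have
\begin{equation}\label{fourier}
\widehat\mm_Y(\beta):=\int e(-\eta(\beta))\,d\mm_Y(\eta)=\sum_{\gamma\mapsto\beta}\kappa_\gamma(Y).
\end{equation}
In particular $\mm_Y$ is a probability measure, and in case (I) it is given by (\ref{series}). By the second property, $\mm=\int\mm_Y\,d\Prob$ is $\g_s$-invariant. Writing $dZ=d\eta\,d\Prob(Y)$, we have
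\begin{equation}\label{palm}
\int\Phi\,d\mm=\int\!\!\int_{[0,1]^2}\Phi(Z+\xi)\,\rho_Z(d\xi)\,dZ,\qquad\int\rho_Z\,dZ={\rm Leb}.
\end{equation}
A property holds $\mm$-almost everywhere if and only if it holds at $Z+\xi$ for $dZ$-almost every $Z$ and $\rho_Z$-almost every $\xi$.

Let $\PP$ be the invariant set of those $Z$ for which $U^+$ has a nonzero invariant vector. Thus $Z+\xi\in\PP$ exactly when $\la$ is an eigenvalue at $Z$.

\begin{lemma}\label{point}
If $\nu$ is a $\g$-invariant measure on $\hM$ projecting to $\Prob$, then $\nu(\PP\setminus\OO)=0$. Moreover, $\mm(\PP)=0$.
\end{lemma}

\begin{proof}
If $u,u'$ are invariant sections, then $u'\otimes u^*$ is scalar by (G3). So for $\nu$-almost every $Z\in\PP$ there is exactly one invariant unit vector $u$, up to a phase. Let $\psi(Z)=\|E^-(\RR\setminus B_r)u\|$. Then $\psi(\g^nZ)=\|E^-(\RR\setminus B_{2^nr})u\|\to0$, and $\psi=0$ almost everywhere by Poincar\'e recurrence. As $r$ is arbitrary, $u$ is invariant under both flows. Hence $u$ is flat and $Z\in\OO$.

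In case (I) we have $\dim\TT_Y>2$ by (G1). Almost every plane $Z+\RR^2$ therefore misses $\OO$, and $\mm(\OO)=0$.
\end{proof}

\section{Renormalization of continuous spectral measures.}

\subsection{Surfaces with two marked points.}

Let $\Prob^{(1)}$ and $\Prob^{(2)}$ be the measures on pairs $(Y,x)$ and on triples $(Y,x,y)$ given by $\Prob$ and by area. Write $x\sim y$ if $x\neq y$ and some path from $x$ to $y$ has zero holonomy. Each $x$ has countably many such partners. The triples with $x\sim y$ thus carry an $SL(2,\RR)$-invariant $\sigma$-finite measure $\Theta_\infty$, given by $\Prob^{(1)}$ and by counting the partners.

\begin{lemma}\label{two}
If $X$ is primitive, then $\Theta_\infty$-almost every triple is generic for $\Prob^{(2)}$ under $\g^{-1}$.
\end{lemma}

The proof is an instance of the analysis of marked points by P.~Apisa and A.~Wright \cite{AW}.

\begin{proof}
By (B) and rotation invariance, almost every triple is generic in its orbit closure. Suppose that the lemma fails. By (A), the triples of a set of positive measure then share an orbit closure ${\mathcal N}$ of less than full dimension.

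Some sheet of ${\mathcal N}$ contains a set of positive measure in a hypersurface $\hol(\gamma)=0$, where $\gamma$ is a path from $x$ to $y$. By linearity and connectedness, every sheet is such a hypersurface. By ergodicity, the restriction of $\Theta_\infty$ to ${\mathcal N}$ is proportional to the affine measure, and so is finite.

Let $C$ be the fibre of ${\mathcal N}$ over a typical $Y$. It is closed in the space of pairs of distinct points of $Y\setminus\Sigma$, it is locally the graph of a translation, and it has finite area. A pair stays in $C$ under any parallel motion of its two points that avoids $\Sigma$.

The number of preimages of a point under either projection $C\to Y$ is thus integrable and invariant under both flows. So it equals a finite constant almost everywhere. Since the projections are local isometries, it never exceeds that constant. The metric completion of $C$ therefore adds only finitely many points, each with a coordinate in $\Sigma$.

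A component of the completion is a closed translation surface with two distinct translation coverings onto $Y$. Its periods have finite index in those of $Y$, so it does not cover a torus. By (D) and (G1), the two coverings differ by a nontrivial translation automorphism of $Y$. The quotient by this automorphism contradicts (G1).
\end{proof}

\subsection{Convergence in the mean.}

A {\it spectral mixture} is a measure $\nu$ on $\hM$ of the form
$$
\int\Phi\,d\nu=\int\!\!\int\Phi(Z+\la)\,d\sigma_u^Z(\la)\,dq(Z,u).
$$
Here $q$ is a probability measure on pairs $(Z,u)$, $u\in L^2(Z)$, which projects to $\Prob$ and satisfies $|\nu|=\int\|u\|^2dq<\infty$. The restriction of a spectral mixture to a Borel set is again one: replace $u$ by a spectral projection of $u$.

\begin{proposition}\label{mean}
If $\nu$ is a spectral mixture and $\nu(\PP)=0$, then
$$
\frac1N\sum_{n<N}\g^n_*\nu\ \to\ |\nu|\,\mm\quad\text{weakly}.
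$$
\end{proposition}

\begin{proof}
It suffices to consider test functions
\begin{equation}\label{test}
\Phi(Y,\eta)=\sum_{\beta\in\Gamma_Y}\psi(Y,\beta)\,e(-\eta(\beta)),
\end{equation}
where $\psi$ is continuous with compact support in the space of pairs $(Y,\beta)$. Write $(a,b)$ for the holonomy of $\beta$ on $Y$. Then
$$
\int\Phi\circ\g^n\,d\nu=\int\sum_\beta\psi(\g^nY,\beta)\,e(-\eta(\beta))\,\langle U_b^+u,u\rangle\,dq .
$$
Below, $o(1)$ denotes an error whose contribution to this integral tends to zero as $n\to\infty$.

In all nonzero terms $a=O(2^{-n})$. So, up to $o(1)$, we may replace $e(-\eta(\beta))U_b^+$ by the operator
$$
V=e(-\eta(\beta))\,U_b^+U_a^-,\qquad Vu(x)=G(x)u(\varphi x).
$$
Here $\varphi=h_a^-h_b^+$, and $G(x)$ is unitary. Let $A$ be the set of fixed points of $\varphi$. By (G2) it is the union of the sets $A_\gamma$ with $\gamma\mapsto\beta$. On $A_\gamma$ the twist cancels, and $G=G_\gamma$.

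The map $\varphi$ and the set $A$ do not change when $Y$ is replaced by $\g^nY$. Time $t$ on $Y$ is time $2^{-n}t$ on $\g^nY$, and the law of $\g^nY$ does not depend on $n$. Hence, for fixed $t$, the area of $A\,\triangle\,h_t^+A$ is $o(1)$. Since $U_b^+$ commutes with $U_t^+$, it follows that
$$
\langle1_SVu,u\rangle=\langle1_SVU_t^+u,U_t^+u\rangle+o(1)
$$
for $S=A$ and for $S=M\setminus A$. Averaging over $t\in[0,T]$ gives
\begin{equation}\label{kernel}
\langle1_SVu,u\rangle=\int_S\tr\big(G(x)\,k_T(\varphi x,x)\big)\,dx+o(1),
\end{equation}
where
$$
k_T(y,x)=\frac1T\int_0^TU_t^+u(y)\otimes U_t^+u(x)^*\,dt .
$$

{\it The fixed points.} The section $k_T(x,x)$ of ${\rm End}\,\LL$ is an ergodic average. By (G3) it tends in $L^1$ to the scalar $\|u\|^2/d$ as $T\to\infty$. By (\ref{fourier}), the set $A$ therefore contributes $\|u\|^2\,\widehat\mm_{\g^nY}(\beta)+o(1)$. By the ergodic theorem for $\Prob$, the Ces\`aro limit of the total contribution is $|\nu|\int\Phi\,d\mm$.

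{\it The remaining points.} On a torus there are none, so let $X$ be primitive. Let $\Theta$ be the measure on the triples $(Y,x,\varphi x)$, $x\notin A$, given by $\sum_\beta|\psi(Y,\beta)|\,d\Prob^{(1)}(Y,x)$. It is finite and absolutely continuous with respect to $\Theta_\infty$. By Lemma \ref{two},
$$
\Theta_N:=\frac1N\sum_{n<N}\g_*^{-n}\Theta\ \to\ |\Theta|\,\Prob^{(2)} .
$$
Let $H_T(Y,x,y)$ be the $q$-expectation of $\|k_T(y,x)\|_{HS}$ given $Y$. By (\ref{kernel}), the Ces\`aro mean of the contribution of $M\setminus A$ is at most $\sqrt d\int H_T\,d\Theta_N+o(1)$ in absolute value.

We may pass to the limit here although $H_T$ is only measurable. Indeed, trivialize the bundles measurably, and realize the conditional measures of $q$ as images of Lebesgue measure on $[0,1]$. The values $U_t^+u(x)$ then form a square-integrable function ${\bf u}(Y,x)$ with values in a fixed Hilbert space. The function $H_T$ is a seminorm of the tensor ${\bf u}(Y,y)\otimes{\bf u}(Y,x)^*$, bounded by the product of the norms of its factors. Both marginals of $\Theta_N$ are bounded by a fixed multiple of $\Prob^{(1)}$. So replacing ${\bf u}$ by a continuous compactly supported approximation in $L^2(\Prob^{(1)})$ makes an error that is small uniformly in $N$.

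The limit is at most $\sqrt d\,|\Theta|\int\|k_T\|_{L^2(M\times M)}\,dq$, and
$$
\|k_T\|^2_{L^2(M\times M)}=\frac1{T^2}\int_0^T\!\!\int_0^T|\langle U_{t-t'}^+u,u\rangle|^2\,dt\,dt' .
$$
Since $\nu(\PP)=0$, almost every $\sigma_u^Z$ is continuous. By Wiener's lemma the last expression tends to zero as $T\to\infty$.
\end{proof}

\begin{corollary}\label{ergodic}
The measure $\mm$ is ergodic for $\g$.
\end{corollary}

\begin{proof}
Let $\mm'$ be the restriction of $\mm$ to an invariant set. Write $\mm'$ by means of (\ref{palm}), and move each point $Z+(\la,\mu)$ to $Z+\la$. By the third property of $\rho_Z$, the result is a spectral mixture $\nu$, and $\nu(\PP)=0$ by Lemma \ref{point}. The map $\g$ contracts the coordinate $\mu$, so $\g^n_*\nu\to\mm'$. Proposition \ref{mean} gives $\mm'=|\mm'|\,\mm$.
\end{proof}

\subsection{The dimension of $\mm$ in the direction of frequency.}

\begin{proposition}\label{smb}
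There exists $\delta>0$ such that for $\mm$-almost every $Z$ and every $R>0$ we have
$$
\lim_{r\to0}\frac{\log\rho_Z(B_r\times B_R)}{\log r}=\delta .
$$
\end{proposition}

The existence of the limit is proved as in the work of F.~Ledrappier and L.-S.~Young \cite{LY} and of D.-J.~Feng and H.~Hu \cite{FH}.

\begin{proof}
Let $\chi$ equal $1$ on $B_1$, vanish outside $B_2$, and be linear in between. Put
$$
\phi_k(Z)=\log_2\frac{\int\chi(\la)\,1_{|\mu|\leq2^{-k}}\,d\rho_Z}{\int\chi(2\la)\,1_{|\mu|\leq2^{-k}}\,d\rho_Z}\ \geq0 .
$$
By differentiation of measures, $\phi_k$ converges $\mm$-almost everywhere. The limit $\phi$ is the same expression for the conditional measure of $\rho_Z$ on the line $\mu=0$.

We check that $\sup_k\phi_k$ is integrable. Let $I$ be either half of $[0,1]$. For $\xi\in I\times[0,1]$ we have
$$
2^{\phi_k(Z+\xi)}\leq\frac{\rho_Z([-2,3]\times B(\mu,2^{-k}))}{\rho_Z(I\times B(\mu,2^{-k}))}.
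$$
By the covering lemma on the line, the set of those $\xi\in I\times[0,1]$ for which $\sup_k\phi_k(Z+\xi)>j$ has $\rho_Z$-measure at most $2^{1-j}\rho_Z([-2,3]\times[-1,2])$. By (\ref{palm}), $\mm\{\sup_k\phi_k>j\}\leq C2^{-j}$.

Maker's ergodic theorem \cite{Mak} allows one to replace the function in an ergodic average by a dominated sequence converging to it. Therefore
\begin{equation}\label{defdelta}
\frac1n\sum_{k<n}\phi_k(\g^kZ)\ \to\ \delta:=\int\phi\,d\mm .
\end{equation}
The sum telescopes to $-\log_2\int\chi(2^n\la)1_{|\mu|\leq1}\,d\rho_Z+O(1)$. This proves the formula for $R=1$. Invariance under $\g$ and monotonicity extend it to all $R$.

Suppose that $\delta=0$. Then $\phi=0$, so the conditional measure gives no mass to $\{1/2<|\la|<2\}$. By invariance it is concentrated at $0$. For almost every $Z$, the measure $\rho_Z$ is then carried by a graph $\la=\alpha(\mu)$, whence $E^+(I)=E^-(\alpha^{-1}I)$. So the two resolutions commute. For bounded $I,J$ the operator $E^+(I)E^-(J)$ is then a projection of finite rank, and $\rho_Z$ is purely atomic. This contradicts $\mm(\PP)=0$.
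\end{proof}

\section{Proof of the Limit Theorem.}

\subsection{Outline of the proof.}

For a surface $Y$, let $Y_t$ be the surface with the forms $(dx-t\,dy,\,dy)$. Its vertical flow is the flow on $Y$ with velocity $(t,1)$. We have $(\g^nY_{t})_{t'}=\g^nY_{t+4^{-n}t'}$.

Fix a smooth section $f$ of $\LL\otimes L_{\eta_0}$ vanishing near $\Sigma$. Set
$$
Z_{t,\la}=(X_t,\eta_0+\la\,dy),\qquad\sigma^t=\sigma_f^{Z_{t,0}} .
$$
Let $\Lambda_t$ be the countable set of those $\la$ for which $Z_{t,0}+(\la,\mu)\in\OO$ for some $\mu$. These are the eigenvalues of the common eigenfunctions.

\begin{proposition}\label{generic}
For almost every $t\in[0,1)$ and $\sigma^t$-almost every $\la\notin\Lambda_t$, the point $Z_{t,\la}$ is generic for $\mm$.
\end{proposition}

We first show that magnifications of $\sigma^t$ are again spectral measures in the limit. By Proposition \ref{mean}, every limit distribution of a typical orbit is then a multiple of $\mm$ plus a measure on $\OO$. This use of magnifications follows H.~Furstenberg \cite{Fu} and M.~Hochman and P.~Shmerkin \cite{HS}.

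To exclude $\OO$, we show that the distance from the orbit to $\OO$ grows at most of the times when it is small. As in \cite{AF}, the growth comes from the Kontsevich--Zorich cocycle. Approach along the contracted direction $dx$ is ruled out by the horizontal smoothness of $f$.

By (B) and (E), we may assume that $X_t$ is generic for $\Prob$ and has an ergodic vertical flow. The dyadic intervals $I_n\ni t$ and $J_n\ni\la$, of lengths $4^{-n}$ and $2^{-n}$, and the notion of a regular scale are defined in the Appendix. The word {\it density} always means upper density.

\subsection{Magnification of a spectral measure.}

Let $\Omega\subset\MM$ be compact. Choose $r<1/100$ so that all saddle connections of the surfaces $Y_t$, $Y\in\Omega$, $|t|\leq1$, are longer than $100r$. Take a smooth $p\geq0$ supported in $(-r,r)$ with $\int p=1$. Then $|\hat p|\geq1/2$ on $B_2$. Using the group $U^+$ of the point $\g^nZ_{t,\la}$, set
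$$
w=\int p(b)\,U_b^+f\,db .
$$
The spectral measure of $w$ is the image of $\sigma^t$ under $\la'\mapsto2^n(\la'-\la)$, multiplied by $|\hat p|^2$. Put $\vartheta(\la)=(1+\la^2)|\hat p(\la)|^2$ and
$$
S(n,t,\la)=4^{-n}+\int\vartheta(2^n(\la'-\la))\,d\sigma^t(\la').
$$

\begin{lemma}\label{local}
There is a constant $C=C(\Omega,f)$ such that, if $\g^nX_t\in\Omega$, $|t_1-t|\leq4^{-n}$ and $R\geq1$, then
$$
\|w\|_\infty^2\leq C\,S(n,t_1,\la),\qquad\|E^-(\RR\setminus B_R)w\|^2\leq\frac CR\,S(n,t,\la).
$$
\end{lemma}

\begin{proof}
Let $w_1$ be defined like $w$, with $t_1$ in place of $t$. We work on $\g^nX_{t_1}$, where the horizontal covariant derivative of $f$ is $O(2^{-n})$.

The value $w(x)$ is an integral of $f$ along a segment through $x$ that makes an angle at most $\pi/4$ with the vertical. Extend this segment to height $4r$. On at least one side it can be slid horizontally through the distance $10r$ without meeting $\Sigma$, since otherwise there would be a short saddle connection. The region swept out contains an embedded rectangle of width $r$ and height $4r$. As the connection is flat, every point $x'$ on the horizontal midline of this rectangle satisfies
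$$
|w(x)|\leq|w_1(x')|+C2^{-n}.
$$
Apply the Sobolev inequality on the vertical segment through $x'$ and average over $x'$. This gives $|w(x)|^2\leq C(\|w_1\|^2+\|\nabla_yw_1\|^2+4^{-n})$, which is the first bound.

Now take $t_1=t$ and $|a|\leq1$. Outside a set of points $x$ of area $O(|a|)$, the vertical segment through $x$ can be moved horizontally by $a$ without meeting $\Sigma$. Hence $\|U_a^-w-w\|^2\leq C|a|\,S(n,t,\la)$. Averaging over $|a|\leq1/R$ gives the second bound.
\end{proof}

Fix $t$, and write $\sigma=\sigma^t$ and $Z_\la=Z_{t,\la}$. Let $\la$ be $\sigma$-typical. The function $\vartheta$ decays faster than any power. So, by Lemma \ref{regular}, at every large $A$-regular scale we have
\begin{equation}\label{Sbound}
S(n,t,\la_0)\leq C(A,\Omega)\,\sigma(J_n)\quad\text{whenever }|\la_0-\la|\leq2^{1-n}.
\end{equation}

Let $\la_n$ be the left endpoint of $J_n$, and put $Z^{(n)}=\g^nZ_{\la_n}$. Let $\tau_n$ be the conditional measure of $\sigma$ on $J_n$, rescaled to $[0,1]$. Denote by ${\mathcal C}_K$ the set of pairs $(Z,\tau)$ such that, for every integer $R\geq1$,
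\begin{equation}\label{domin}
\tau\leq K\rho_Z(\,\cdot\times B_R)+\text{a measure of mass at most }K/R .
\end{equation}
This set is closed by Proposition \ref{joint}. For any Borel set $I$,
$$
\|E^+(I)w\|^2\leq2d\,\rho(I\times B_R)\,\|w\|^2+2\|E^+(I)E^-(\RR\setminus B_R)w\|^2 .
$$
Lemma \ref{local} and (\ref{Sbound}) therefore yield the following.

\begin{corollary}\label{mostscales}
For $\sigma$-almost every $\la$, the density of those $n$ for which $(Z^{(n)},\tau_n)\notin{\mathcal C}_K$ tends to zero as $K\to\infty$.
\end{corollary}

\begin{lemma}\label{limits}
For $\sigma$-almost every $\la$, every limit point of the empirical distributions of the orbit $\g^nZ_\la$ is a probability measure equal to a multiple of $\mm$ plus a measure on $\OO$.
\end{lemma}

\begin{proof}
Such a limit $\nu$ is $\g$-invariant and projects to $\Prob$. For $\Phi\in C_c(\hM)$, the function $\la\mapsto\Phi(\g^nZ_\la)$ is uniformly almost constant on the intervals $J_{n+k}$ when $k$ is large. By Lemma \ref{martingale}, its Ces\`aro means are asymptotic to those of $\int\Phi(Z^{(n)}+\la')\,d\tau_n(\la')$.

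Pass to a subsequence along which the empirical distributions of the pairs $(Z^{(n)},\tau_n)$ converge, say to $q$. Then
$$
\int\Phi\,d\nu=\iint\Phi(Z+\la')\,d\tau(\la')\,dq(Z,\tau).
$$
By Corollary \ref{mostscales}, $q$-almost every pair lies in some ${\mathcal C}_K$. For such a pair, $\tau$ is absolutely continuous with respect to $E^+$. Thus $\tau=\sigma_u^Z$ for a unit vector $u$, which can be chosen measurably.

So $\nu$ is a spectral mixture. Its restriction to the complement of $\PP$ is an invariant spectral mixture, hence a multiple of $\mm$ by Proposition \ref{mean}. Its restriction to $\PP$ is carried by $\OO$, by Lemma \ref{point}.
\end{proof}

This proves Proposition \ref{generic} in case (II). For the rest of the section we are in case (I).

\subsection{Approach to the zero section along the contracted direction.}

Any lift to $\WW_Y$ of a point $\eta\in\TT_Y$ can be written as
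\begin{equation}\label{lift}
\la'dy+\mu'dx+v,
\end{equation}
where $v$ is orthogonal to $dx$ and $dy$ for the intersection form. Its squared Hodge norm is $\la'^2+\mu'^2+|v|_Y^2$. The class $v$ does not change along an $SL(2,\RR)$-orbit. Under $\g$ the coordinate $\la'$ is doubled, $\mu'$ is halved, and $|v|$ changes by a factor of at most $2$.

\begin{lemma}\label{riesz}
For every surface $Y$ and every nonzero $v\in H^1(M,\RR)$ we have $\liminf_n|v|_{\g^nY_t}>0$ for almost every $t$.
\end{lemma}

\begin{proof}
Let $\Pi(z)$, $\Im z>0$, be the period matrix of the complex structure defined by $dx+z\,dy$. It is holomorphic in $z$ and has positive imaginary part. So its entries belong to the Nevanlinna class and have finite boundary values almost everywhere. If ${\bf a},{\bf b}$ are the period vectors of $v$, then
$$
|v|_z^2=({\bf b}-\Pi{\bf a})^*(\Im\Pi)^{-1}({\bf b}-\Pi{\bf a}).
$$
The surface $\g^nY_t$ corresponds to $z=-t+4^{-n}i$. If the lemma failed, the boundary values of ${\bf b}-\Pi{\bf a}$ would vanish on a set of positive measure. Then ${\bf b}=\Pi{\bf a}$ identically, and so ${\bf a}={\bf b}=0$.
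\end{proof}

Only countably many classes $v$ occur in lifts of the points $Z_{t,\la}$. We may therefore assume that $t$ satisfies the conclusion of Lemma \ref{riesz}, with $Y=X$, for all the nonzero ones.

Call $n$ {\it $K$-critical} if $\g^nZ_\la$ has a lift (\ref{lift}) of norm at most $2^{-K}$ with $|v|\leq|\mu'|/K$.

\begin{lemma}\label{critical}
For $\sigma$-almost every $\la\notin\Lambda_t$, the density of the $K$-critical $n$ tends to zero as $K\to\infty$.
\end{lemma}

\begin{proof}
The lifts are indexed by lattice vectors. For each of them, $\mu'$ and $v$ do not depend on $\la$, and $\la'=2^n(\la-\la^*)$ for some number $\la^*$. So the set of frequencies for which $n$ is $K$-critical is covered by the intervals $B(\la^*,2^{-n-K})$, taken over the lifts satisfying
\begin{equation}\label{cand}
|\mu'|\leq2^{-K},\qquad|v|\leq|\mu'|/K .
\end{equation}
While $\g^nX_t$ stays in a compact set, boundedly many of these intervals meet $J_n$.

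Fix $\la\notin\Lambda_t$ and $K$. Consider the lifts which satisfy (\ref{cand}) and $2^n|\mu'|\leq K$, and whose interval meets $J_n$. At time zero all their components are bounded, so they come from a finite set of lattice vectors. Each of these is irrelevant for large $n$. If $v\neq0$, then (\ref{cand}) eventually fails by Lemma \ref{riesz}. If $v=0$, then $\la^*\in\Lambda_t$, so $\la^*\neq\la$. We may thus assume that
\begin{equation}\label{cand2}
2^n|\mu'|>K .
\end{equation}

Let $f_x$ be the horizontal covariant derivative of $f$ on $X$. For $\sigma$-almost every $\la$, the spectral measure of $f_x$ gives each interval centred at $\la$ at most $C(\la)$ times its $\sigma$-mass.

{\it Claim. Consider a sequence of large $A$-regular scales $n$, and of lifts as above, along which $K\to\infty$ and $\g^nX_t$ tends to a surface $Y$ with an ergodic vertical flow. Then $\sigma(B(\la^*,2^{1-n-K}))/\sigma(J_n)\to0$.}

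Work at the point $Z^*=\g^nZ_{\la^*}$, in the trivialization in which the connection form is $\mu'dx+v$. Here we represent $v$ by a closed form $v_xdx+v_ydy$ that vanishes near $\Sigma$ and has derivatives of every order $O(|v|)$. Divide $f$, $f_x$ and $w$ by $\sigma(J_n)^{1/2}$. The spectral measures of $f$ and $f_x$ at $Z^*$ then give $B_R$ mass $O(R^A)$ for $R\geq1$. By the Cauchy--Schwarz inequality in the spectral representation,
\begin{equation}\label{pairing}
|\langle f,u\rangle|+|\langle f_x,u\rangle|\leq C\sum_{j\leq A}\|\nabla_y^ju\|
\end{equation}
for every $u$ in the domain of these powers of the generator $\nabla_y$ of $U^+$.

Integrating the identity $\nabla_xf=2^{-n}f_x$ over the surface gives
$$
2\pi i\,\big(\mu'\langle f,1\rangle+\langle f,v_x\rangle\big)=2^{-n}\langle f_x,1\rangle .
$$
By (\ref{cand}), (\ref{cand2}) and (\ref{pairing}), it follows that $\langle f,1\rangle=O(1/K)$. The function $\int p(b)U_{-b}^+1\,db-1$ is $O(|v|)$, together with its vertical derivatives. So (\ref{pairing}) also gives $\langle w,1\rangle\to0$.

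Let $Q=E^+(B_\eps)E^-(B_R)$ at $Z^*$. Both covariant derivatives of the function $1$ tend to zero, so $\|Q1\|\to1$. Since $Z^*\to(Y,0)$, we have $\limsup\|Q\|_{HS}^2\leq\rho_{(Y,0)}(B_\eps\times B_R)$. On the orthogonal complement of $1$, the squared norm of $Q$ is at most $\|Q\|_{HS}^2-\|Q1\|^2$. Together with Lemma \ref{local} and (\ref{Sbound}), this gives
$$
\limsup\|E^+(B_\eps)w\|^2\leq C\big(\rho_{(Y,0)}(B_\eps\times B_R)-1\big)+C/R .
$$
By ergodicity, $\rho_{(Y,0)}(\{0\}\times B_R)=1$. Letting $\eps\to0$ and then $R\to\infty$ proves the claim.

Now let $\eps>0$. Choose $A$ so that the scales which are not $A$-regular have density at most $\eps$. Choose a compact set of measure greater than $1-\eps$ consisting of surfaces with an ergodic vertical flow. By the claim, it has a neighbourhood $U$ such that the following holds for all large $K$. If $n$ is large and $A$-regular and $\g^nX_t\in U$, then the intervals of generation $n+K$ containing a frequency for which $n$ is $K$-critical have conditional probability at most $\eps$ in $J_n$. By Lemma \ref{martingale}, the $K$-critical $n$ have density at most $3\eps$.
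\end{proof}

\subsection{Expansion in the remaining directions.}

Fix $c>0$ such that $2c$ is less than every positive Lyapunov exponent on $\WW$. Call $n$ {\it $k$-slow} if $\g^nZ_{t,\la}$ has a lift (\ref{lift}) of norm at most $1$ such that $v\neq0$ and
$$
|v|_{\g^{n+k}X_t}\leq2^{ck}|v|_{\g^nX_t}.
$$

\begin{lemma}\label{slow}
For almost every $t$ and $\sigma^t$-almost every $\la$, the density of the $k$-slow $n$ tends to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
Put
$$
b_k(Y)=\sup_{v\in\WW_Y\setminus\{0\}}{\rm Leb}\{t\in[0,1]:|v|_{\g^kY_t}\leq2^{2ck}|v|_Y\}.
$$
This function is upper semicontinuous. We first show that $b_k\to0$ almost everywhere (compare \cite{CE}).

For almost every $Y$ and almost every $t$, the Oseledets theorem holds at $Y_t$. Let $E^s(t)\subset\WW_Y$ be the stable space. By Lemma \ref{riesz}, a given $v\neq0$ lies in $E^s(t)$ only for a null set of $t$. By compactness of the sphere, the measure of $\{t:\angle(v,E^s(t))\leq\alpha\}$ tends to zero with $\alpha$, uniformly in $v$. By (C), for $k\geq k_0(t,\alpha)$ all vectors making an angle at least $\alpha$ with $E^s(t)$ are expanded by more than $2^{2ck}$. Hence $b_k(Y)\to0$.

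Now apply the Appendix to the measure ${\bf M}=dt\,d\sigma^t(\la)$. Let $n$ be a large $A$-regular scale with $\g^nX_t$ in a compact set $\Omega$. For all $t',t_1\in I_n$, Lemma \ref{local}, applied to a larger compact set, gives $\sigma^{t'}(J_n)\leq C\,S(n,t_1,\la)$. Averaging over $t_1$, we get
$$
\sigma^{t'}(J_n)\leq C(A,\Omega)\,4^n\,{\bf M}(I_n\times J_n).
$$
So, given the cell $I_n\times J_n$, the law of the first coordinate has density at most $C(A,\Omega)$ with respect to normalized Lebesgue measure on $I_n$.

At most $C(\Omega)$ classes $v$ occur in lifts of norm at most $1$ over the cell. Hodge norms at time $n$ vary by a bounded factor over $I_n$, and those at time $n+k$ vary by a bounded factor over $I_{n+k}$. Let $t_n$ be the left endpoint of $I_n$, and let $k$ be large. The cells of generation $n+k$ containing a point for which $n$ is $k$-slow then have conditional probability at most $C'(A,\Omega)\,b_k(\g^nX_{t_n})$.

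The surface $\g^nX_{t_n}$ equals $Y_{-s}$ for $Y=\g^nX_t$ and some $s\in[0,1]$. It is convenient to define $b_k$ with $[-1,1]$ in place of $[0,1]$, which changes nothing above. The same estimate then bounds the conditional probability by $C'(A,\Omega)\,b_k(\g^nX_t)$.

Given $\eps$, choose $A$ and $\Omega$ so that the excluded scales have density at most $\eps$. For large $k$, the open set $\{b_k<\eps/C'\}$ has measure greater than $1-\eps$. Since $X_t$ is generic, Lemma \ref{martingale} shows that the $k$-slow $n$ have density at most $3\eps$.
\end{proof}

\subsection{Conclusion of the proof.}

\begin{proof}[Proof of Proposition \ref{generic}]
Take $(t,\la)$, $\la\notin\Lambda_t$, satisfying Lemmas \ref{limits}, \ref{critical} and \ref{slow}. Suppose that along a sequence $N_j$ the empirical distributions tend to a measure $\nu$ with $\nu(\OO)=\alpha>0$.

Let $D(Z)$ be the binary logarithm of the norm of the shortest lift of $Z$, and put $D_n=D(\g^nZ_{t,\la})$. These numbers are finite, and $|D_{n+1}-D_n|\leq1$. Given $\eps>0$, make the following choices in turn.
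\begin{enumerate}
\item Choose $K$ so that the $K$-critical $n$ have density at most $\eps$.
\item Choose $k$ so that the $k$-slow $n$ have density at most $\eps$ and $\log_2(K+2)\leq ck/2$.
\item Choose $L\geq K$ so that $\nu\{|D+L|\leq k\}\leq\eps$. Require also that, outside a set of $n$ of density $\eps$, any lift of norm at most $2^{-L}$ at time $n+k$ is the shortest one.
\end{enumerate}
Put $\overline D_n=\min(D_n,-L)$. The sum $\sum_{n<N}(\overline D_{n+k}-\overline D_n)$ telescopes and is bounded above, uniformly in $N$. Each term is at least $-k$, and it vanishes if $D_n>-L+k$.

Suppose that $D_n<-L-k$ and that $n$ is in none of the three exceptional sets. The shortest lift has $|\mu'|<K|v|$, so its norm is at most $(K+2)\max(|\la'|,|v|)$. After $k$ steps its norm is at least $2^{ck}\max(|\la'|,|v|)$, and it is still the shortest lift. The corresponding term is therefore at least $ck/2$.

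Dividing by $N_j$ and passing to the limit, we obtain
$$
0\geq(\alpha-3\eps)\,ck/2-4\eps k .
$$
This is false for small $\eps$. Hence $\nu(\OO)=0$, and $\nu=\mm$ by Lemma \ref{limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limthm}]
Ergodicity follows from Corollary \ref{ergodic}. Apply Proposition \ref{generic} to a countable dense family of sections $f$. Every spectral measure is absolutely continuous with respect to the sum of theirs.

Since the vertical flow of $X_t$ is ergodic, the eigenspace of each $\la\in\Lambda_t$ is spanned by a common eigenfunction. So the spectral measure of a vector orthogonal to the common eigenfunctions does not charge $\Lambda_t$.

Genericity for $\g$ implies equidistribution under the flow. Up to a shift of time and a rescaling of $\la$, the orbit of $Z_{t,\la}$ is asymptotic to the orbit in the theorem, with $\theta$ the direction of $(t,1)$. Replacing $X$ by finitely many of its rotations covers all directions.
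\end{proof}

\section{Proof of Theorem \ref{dimthm}.}

\subsection{Existence of the local dimension.}

Let $t$ satisfy Proposition \ref{generic}, and keep the notation $\sigma=\sigma^t$, $Z_\la=Z_{t,\la}$.

\begin{proposition}\label{exact}
At $\sigma$-almost every $\la\notin\Lambda_t$, the measure $\sigma$ has local dimension $\delta$.
\end{proposition}

\begin{proof}
Take a typical $\la$ and $\eps>0$. By Corollary \ref{mostscales}, there are $K$ and a compact set $\Omega$ such that $(Z^{(n)},\tau_n)\in{\mathcal C}_K$ and $\g^nX_t\in\Omega$ outside a set of $n$ of density $\eps$. Take an integer $R\geq2K/\eps$. Let ${\mathcal G}_k$ be the open set of those $Z$ for which
$$
2^{-(\delta+\eps)k}<\rho_Z\big({\rm int}(B_{2^{-k}}\times B_R)\big),\qquad\rho_Z(B_{2^{-k}}\times B_R)<2^{-(\delta-\eps)k}.
$$
By Proposition \ref{smb}, $\mm({\mathcal G}_k)>1-\eps$ for large $k$. By Proposition \ref{generic}, $\g^nZ_\la\in{\mathcal G}_k$ outside a set of $n$ of density $\eps$.

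Put $\ell_n=-\log_2\sigma(J_n)$ and $i_n=\ell_{n+k}-\ell_n$. Thus $i_n=-\log_2\tau_n(J)$, where $J\subset[0,1]$ is the rescaled copy of $J_{n+k}$. We single out two kinds of dyadic intervals $J$ of length $2^{-k}$.

The first kind satisfy $\tau_n(J)>2K\rho_{Z^{(n)}}(J\times B_R)$. By (\ref{domin}), their total $\tau_n$-mass is at most $2K/R\leq\eps$.

The second kind contain a point $\la'$ with $Z^{(n)}+\la'\in{\mathcal G}_k$ and satisfy $\tau_n(J)<2^{-(\delta+2\eps)k}$. The mass $\rho_{Z^{(n)}}([-1,2]\times B_R)$ is bounded over $\Omega$. So there are $O(2^{(\delta+\eps)k})$ such intervals, and their total mass is at most $\eps$ for large $k$.

By Lemma \ref{martingale}, outside a set of $n$ of density $O(\eps)$ the interval $J_{n+k}$ is of neither kind and $\g^nZ_\la\in{\mathcal G}_k$. For these $n$,
$$
(\delta-\eps)k-\log_2(2K)\leq i_n\leq(\delta+2\eps)k .
$$

It remains to control the other scales. We always have $i_n\geq0$. Given $J_n$, the probability that $i_n>k+j$ is at most $2^{-j}$. By Lemma \ref{martingale}, the Ces\`aro means of $(i_n-k)_+$ are eventually at most $2$. Hence, for large $k$, all limit points of $(kN)^{-1}\sum_{n<N}i_n$ lie within $O(\eps)$ of $\delta$.

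The sum $\sum_{n<N}i_n$ lies between $k\ell_N-O(1)$ and $k\ell_{N+k}+O(1)$. Therefore $\ell_N/N\to\delta$. By Lemma \ref{regular}, $B(\la,2^{-n-o(n)})\subset J_n\subset B(\la,2^{-n})$, and the proposition follows.
\end{proof}

\subsection{The dimension is less than one.}

\begin{proposition}\label{lessone}
We have $\delta<1$.
\end{proposition}

\begin{proof}
Rotate $X$ to obtain a surface $Y_0$ with a vertical cylinder. Let $\beta_0$ be a multiple of its core curve, with holonomy $(0,b_0)$. Choose the multiple so divisible that the transport in $\LL$ is trivial along every vertical orbit that closes up at time $b_0$. By (\ref{fourier}), $\widehat\mm_{Y_0}(\beta_0)$ is then at least the area of the cylinder.

Take $\Phi$ as in (\ref{test}), with $\psi\geq0$ nonzero and supported near $(Y_0,\beta_0)$. By continuity, $\Re\int\Phi\,d\mm>0$. The functions $F_n(\la)=\Re\,\Phi(\g^nZ_\la)$ are trigonometric polynomials with uniformly bounded sums of coefficients. Their frequencies lie in $\pm2^n[b,2b]$ for some $b>0$.

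For small $\eps>0$ and $j=0,1,2$, form the Riesz products
$$
R_{N,j}=\prod_{n<N,\ n\equiv j\ ({\rm mod}\ 3)}(1+\eps F_n).
$$
Each has constant term $1$ and no other frequency in $B_{b/2}$. So their integrals over unit intervals are uniformly bounded. Moreover, $\log R_{N,j}$ varies by $O(1)$ on intervals of length $2^{-N}$.

If $Z_\la$ is generic for $\mm$, then $\max_jR_{N,j}(\la)\geq2^{c'N}$ for all large $N$, where $c'>0$ does not depend on $\la$. In a unit interval, the set where this inequality holds is covered by $O(2^{(1-c')N})$ intervals of length $2^{-N}$. So the generic frequencies form a set of Hausdorff dimension less than $1$.

For some $f$ of our dense family, $\sigma$ gives positive mass to the complement of $\Lambda_t$. In case (II) this is clear. In case (I), common eigenfunctions would otherwise span $L^2$, and the two flows would commute, which fails near a zero of $\omega$. By Propositions \ref{generic} and \ref{exact}, the generic frequencies thus carry a measure of exact dimension $\delta$. Hence $\delta<1$.
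\end{proof}

\subsection{Conclusion of the proof.}

\begin{proof}[Proof of Theorem \ref{dimthm}]
Consider one summand ${\mathfrak H}_i$, and let $\delta_i$ be its number (\ref{defdelta}). By Propositions \ref{smb} and \ref{lessone}, $0<\delta_i<1$. Apply Proposition \ref{exact} to a countable dense family of sections $f$.

Let $u\in{\mathfrak H}_i$. Its spectral measure $\sigma_u$ does not charge $\Lambda_t$. For $\sigma_u$-almost every $\la$ there is a member $f$ of the family such that $\la$ is $\sigma_f$-typical and $\sigma_u(B(\la,r))/\sigma_f(B(\la,r))$ has a positive finite limit. So $\sigma_u$ has exact dimension $\delta_i$.

For a primitive surface there is one summand, with $\LL$ trivial. In that case $\mm$, and with it $\delta$, is determined by the orbit closure.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{rates} and \ref{iet}]
The squared norm of the twisted integral is
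$$
\int\frac{\sin^2\pi T(\la'-\la)}{\pi^2(\la'-\la)^2}\,d\sigma_f^\theta(\la').
$$
It is at least a constant times $T^2\sigma_f^\theta(B(\la,1/2T))$. Summation over dyadic annuli gives the matching upper bound $T^{2-\delta_i+o(1)}$.

The mean square of the correlation is comparable to $\int\sigma_f^\theta(B(\la,1/T))\,d\sigma_f^\theta(\la)$. Egorov's theorem gives the lower bound. Equality holds for the spectral projection of $f$ onto any set of positive measure on which the limit defining the local dimension is uniform. Such projections approximate $f$.

Finally, glue the top of the cylinder $(\RR/{\mathbb Z})\times[0,1]$ to its bottom by ${\bf T}$. The flow with velocity $(\alpha,1)$ is the suspension of $x\mapsto{\bf T}(x+\alpha)$ with roof $1$. For a function of $x$ extended along the flow lines, the spectral measure is the periodic lift of its spectral measure for the map, multiplied by $(\sin\pi\la/\pi\la)^2$. Theorem \ref{dimthm} now gives Corollary \ref{iet}. If the surface is a torus, there is no continuous spectrum.
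\end{proof}

\section{Appendix: Dyadic Partitions.}

Let ${\bf M}$ be a finite measure on $[0,1)\times\RR$. Let ${\mathcal Q}_n$ be the partition into cells $I_n\times J_n$, where $I_n$ is a dyadic interval of length $4^{-n}$ and $J_n$ is an interval of length $2^{-n}$ in a fixed translate of the dyadic grid. A measure $\sigma$ on $\RR$ is treated by placing it on $\{0\}\times\RR$.

\begin{lemma}\label{martingale}
Let $\zeta_n$ be ${\mathcal Q}_{n+k}$-measurable functions, bounded in $L^2({\bf M})$. Then almost surely
$$
\frac1N\sum_{n<N}\big(\zeta_n-{\mathbb E}(\zeta_n\,|\,{\mathcal Q}_n)\big)\to0 .
$$
\end{lemma}

This is the strong law for martingale differences, applied to each residue class modulo $k$. We use it for countably many sequences at once. The parameters in the proofs above may therefore be chosen after the typical point.

For an integer $A$, call the scale $n$ {\it $A$-regular} at $(t,\la)$ if
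$$
{\bf M}\big(I_n\times B(\la,2^{-n}R)\big)\leq AR^A\,{\bf M}(I_n\times J_n)\quad\text{for all }R\geq1 .
$$

\begin{lemma}\label{regular}
For almost every translate of the grid, the following holds at ${\bf M}$-almost every point.
\begin{enumerate}
\item For large $n$ we have ${\bf M}(I_n\times J_n)\geq n^{-2}8^{-n}$. For a measure on $\RR$, we have $\sigma(J_n)\geq n^{-2}2^{-n}$.
\item The distance from $\la$ to the boundary of $J_n$ is $2^{-n-o(n)}$.
\item The density of the scales that are not $A$-regular tends to zero as $A\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the Borel--Cantelli lemma. By Fubini's theorem, we may assume that almost every $\la$ has Lebesgue-typical binary digits with respect to the grid. This gives the second statement.

Write $2^{-n-r_n}$ for the distance from $\la$ to $\partial J_n$, and put $\ell_n=-\log_2{\bf M}(I_n\times J_n)$. The sequence $\ell_n$ is nondecreasing and $\limsup\ell_n/n\leq3$. By the maximal inequality, outside a set of $n$ of density $O(1/H)$ we have $\ell_n-\ell_{n-j}\leq Hj$ for all $j\leq n$.

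The set of $n$ such that $r_{n-j}>H+j/2$ for some $j$ is covered by the intervals $[i,i+2r_i]$ with $r_i>H$. By the ergodic theorem for the doubling map, its density tends to zero as $H\to\infty$.

For the remaining $n$ and all $j\leq n$, the interval $B(\la,2^{j/2-H-n})$ lies in $J_{n-j}$. Its product with $I_n$ therefore has mass at most $2^{Hj}{\bf M}(I_n\times J_n)$. This proves the required bound for $R\leq2^{n/2-H}$. For larger $R$ it follows from the first statement.
\end{proof}

\end{document}
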